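\documentclass[10pt]{amsart}
\usepackage{amsfonts,amssymb,enumitem,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\def\qq{\mathbb{Q}}
\def\rr{\mathbb{R}}
\def\zz{\mathbb{Z}}
\def\cc{\mathbb{C}}
\def\pp{\mathcal{P}}
\def\LL{\mathcal{L}}
\def\HH{\mathcal{H}}
\def\dd{\mathcal{D}}
\def\fa{\mathfrak{a}}
\def\fb{\mathfrak{b}}
\def\fm{\mathfrak{m}}
\def\fp{\mathfrak{p}}
\def\fq{\mathfrak{q}}
\def\fin{\mathrm{fin}}
\def\can{\mathrm{can}}
\newcommand{\pair}[1]{\langle#1\rangle}
\DeclareMathOperator{\divisor}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sec}{Sec}
\DeclareMathOperator{\gr}{gr}

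\begin{document}

\title{The height jump divisor of an arbitrary abelian scheme}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14G40, secondary 11G50, 14K15.}
\keywords{Canonical height, height jump divisor, Lang--N\'eron theorem, N\'eron model, resistive network, wild ramification.}

\begin{abstract}
Biesel, Holmes and de Jong proved that the height jump divisor is effective for jacobians of semistable curves, and bounded it from above. We treat every abelian scheme over a dense open subscheme of a regular noetherian scheme, in any characteristic and with no condition on the reduction. We determine the jump up to a bounded factor, and show that it is piecewise rational. It vanishes precisely when a multiple of the section is locally $\ell$-divisible, and this yields a local form of the Lang--N\'eron theorem. As an application we find the exact order of the error term in the theorem of Tate, Silverman and Green over a base of any dimension.
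\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $A$ be a polarized abelian scheme over a dense open subscheme $U$ of a regular scheme $S$, and let $P\in A(U)$. Pulling back the Poincar\'e bundle gives a line bundle on $U$. The N\'eron models at the generic points of the boundary single out an extension of it to a $\qq$-line bundle $L(P)$ on $S$. If $f\colon T\to S$ is a trait meeting $U$, the same construction can be made on $T$, and the result need not be $f^*L(P)$. The difference is measured by a rational number $j(f;P)$, the multiplicity of the \emph{height jump divisor} of R.~Hain \cite{hain}.

O.~Biesel, D.~Holmes and R.~de Jong \cite{bhj} studied this number when $A$ is the jacobian of a semistable curve over $S$ and $P$ comes from a divisor in the smooth locus. They proved that $j(f;P)\geq 0$. For quasisplit curves and traits through a given point, they showed that $j(f;P)$ is a rational function of the orders of contact $m_i$ of $f$ with the boundary components, and that it is at most $c\cdot\min_i\sum_{k\neq i}m_k$. Over $\cc$, Hodge theory has since given effectivity in much greater generality, and a vanishing criterion at normal crossings points with unipotent monodromy \cite{bp,bghj1,bghj2}. Those methods do not reach positive or mixed characteristic. There wild ramification produces new behavior: the height can jump at a regular point of the boundary (Example \ref{wild}).

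We remove all hypotheses on $A$, on $P$ and on the boundary. For a point $w\in S$ let $\nu_w(P)$ be the jump along the order valuation at $w$, and let $m_f(w)$ be the order of contact of $f$ with the closure of $w$. We find a finite set $\Sigma$ of points of codimension at least two and a constant $c$ such that
\[ c^{-1}\sum_{w\in\Sigma}m_f(w)\,\nu_w(P)\ \leq\ j(f;P)\ \leq\ c\sum_{w\in\Sigma}m_f(w)\,\nu_w(P) \]
for all $f$ and all $P$. (If $S$ is neither quasi-excellent nor local, $P$ must range over a finitely generated group.) We then show that $\nu_s(P)=0$ if and only if a multiple of $P$ is $\ell$-divisible over the strict henselization at $s$. Modulo such points, the local points of $A$ form a lattice of finite rank on which the jump is positive definite.

In \cite{bhj} the bound on the jump is used to reprove the theorem of J.~Tate, J.~Silverman and W.~Green: over a curve, the canonical height $\hat h(P_u)$ is a Weil height in the parameter $u$. Our estimate in mixed characteristic gives the corresponding statement over a base of any dimension. The difference $h_{L(P)}(u)-\hat h(P_u)$ is comparable to the height of $u$ relative to the locus where the height jumps. The classical conclusion holds exactly when this locus is empty.

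\subsection{Outline of the paper}
Sections \ref{prelims} and \ref{defs} contain the definitions. The results are stated in Section \ref{main} and compared with earlier work in Section \ref{connection}. Section \ref{ideals} gives the lower bounds, and Section \ref{computing} the upper bound and piecewise rationality. The vanishing criterion and uniformity in $P$ are proved in Section \ref{vanishing}, and the application to heights in Section \ref{variation}.

\section{Preliminaries}\label{prelims}

Throughout, $S$ is an integral, noetherian, regular, separated scheme of positive dimension with function field $K$, and $A$ is an abelian scheme over a dense open $U\subset S$. As $U$ is regular, $A(U)=A(K)$ \cite[8.4/6]{blr}. We write $\pp$ for the Poincar\'e bundle, fix a polarization $\lambda\colon A\to A^\vee$, and put $\LL=(1,\lambda)^*\pp$. Then $\LL$ is relatively ample and $[n]^*\LL=\LL^{\otimes n^2}$.

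\begin{definition}[Test traits]
A \emph{test trait} is a morphism $f\colon T\to S$ from the spectrum of a discrete valuation ring which sends the generic point into $U$. Its \emph{center} is the image $s$ of the closed point $t$. We write $v_f$ for the valuation of $T$, and also for its pullback to $O_{S,s}$. For a closed subscheme $Y\subset S$ with ideal $I_Y$ we put $m_f(Y)=v_f(I_{Y,s})$. Closed subsets have their reduced structure, and $m_f(w)=m_f(\overline{\{w\}})$.
\end{definition}

A discrete valuation of $K$ with center on $S$ defines a test trait. An example is the order valuation $\ord_s$ of the regular local ring $O_{S,s}$, for $s$ not the generic point. We allow valuations that are not normalized, and scale all quantities accordingly.

\begin{definition}[Canonical order]
Let $O$ be a discrete valuation ring with valuation $v$ and fraction field $F$. Let $A_F$ be an abelian variety over $F$, with points $P\in A_F(F)$ and $Q\in A_F^\vee(F)$. The Poincar\'e bundle extends uniquely to a biextension $\bar\pp$ of the identity components of the N\'eron models \cite[Proposition 2.8]{bhj}. Choose $m,n>0$ such that $mP$ and $nQ$ lie in these components. For $\sigma\in(P,Q)^*\pp$, let $\hat v(\sigma)$ be $1/mn$ times the order of $\sigma^{\otimes mn}$ relative to the lattice $(mP,nQ)^*\bar\pp$.
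\end{definition}

The denominator of $\hat v(\sigma)$ is bounded in terms of the two component groups. The uniqueness of $\bar\pp$ and the N\'eron mapping property give the following standard compatibilities (cf.\ \cite[Section 10]{bhj}). The function $\hat v$ is additive for both biextension laws. It is preserved by biduality, and by the isomorphism $(P,\varphi^\vee Q)^*\pp\cong(\varphi P,Q)^*\pp$ attached to a homomorphism $\varphi$. It does not change when $v$ is extended to a discrete valuation of a larger field.

Since $S$ need not be excellent, we will meet normalizations that are not finite.

\begin{lem}\label{krull}
Let $B$ be the integral closure of a noetherian domain in its fraction field $F$. Then $B$ is an intersection of discrete valuation rings of $F$, and each non-zero prime $\fq$ of $B$ is the center of a discrete valuation of $F$.
\end{lem}
\begin{proof}
By the Mori--Nagata theorem \cite[(33.10)]{nagata}, $B$ is a Krull domain with finitely many primes over each prime of the given domain. So there is a finite subalgebra $B_0$ such that $\fq$ is the only prime over $\fq_0=\fq\cap B_0$. Take a discrete valuation ring of $F$ dominating the noetherian local ring $(B_0)_{\fq_0}$.
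\end{proof}

\section{Admissible extension and the height jump}\label{defs}

\begin{definition}[Admissible extension]
Let $P\in A(U)$ and $Q\in A^\vee(U)$. For a non-zero rational section $\sigma$ of $(P,Q)^*\pp$ put
\[ \divisor_S\sigma=\sum_x \widehat{\ord}_x(\sigma)\cdot\overline{\{x\}}, \]
where $x$ runs over the points of codimension one of $S$. On $U$ this is the usual divisor of $\sigma$. It defines a $\qq$-line bundle $L(P,Q)$ on $S$ extending $(P,Q)^*\pp$.
\end{definition}

\begin{definition}[Height jump]
For a test trait $f$, choose $\sigma$ generating $(P,Q)^*\pp$ at the image of the generic point of $T$. The \emph{height jump}
\[ j(f;P,Q)=\ord_t f^*\divisor_S\sigma-\hat v_f(f^*\sigma) \]
is independent of $\sigma$. We put $L(P)=L(P,\lambda P)$ and $j(f;P)=j(f;P,\lambda P)$, and define
\[ \nu_s(P)=j(\ord_s;P),\qquad W(P)=\{s\in S:\nu_s(P)\neq0\}. \]
At the generic point of $S$ we set $\nu_s=0$.
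\end{definition}

For the jacobian of a semistable curve, $L(P,Q)$ is the inverse of the admissible pairing of \cite{bhj}, and $j(f;P,Q)$ is the multiplicity of their height jump divisor.

The pairing $j(f;P,\lambda P')$ is symmetric and bilinear. Every $Q$ has a multiple of the form $\lambda P'$, so the quadratic form $j(f;\cdot)$ determines all the $j(f;P,Q)$. The jump vanishes if the center of $f$ lies in $U$, and $\nu_s=0$ if $s$ has codimension one. The jump along a valuation of $K$ does not change when $U$ is shrunk.

Finally, the jump is compatible with flat base change $S_1\to S$, for $S_1$ satisfying the same hypotheses as $S$. Indeed, points of codimension one of $S_1$ map to points of codimension at most one, so $\divisor_S\sigma$ pulls back to $\divisor_{S_1}\sigma$.

\section{Statement of the main results}\label{main}

\subsection{Effectivity and bounds for the height jump}

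\begin{thm}\label{mainbound}
Let $P\in A(U)$. The set $W(P)$ is closed, has codimension at least two, is disjoint from $U$, and is independent of $\lambda$. There is a constant $c>0$ such that
\[ c^{-1}\,m_f(W(P))\ \leq\ j(f;P)\ \leq\ c\,m_f(W(P)) \]
for all test traits $f$. In particular $j(f;P)\geq0$, with equality if and only if the center of $f$ lies outside $W(P)$.
\end{thm}

This extends Theorems 4.1 and 4.2(b) of \cite{bhj}. In the quasisplit setting of that paper, $W(P)$ lies in the union of the pairwise intersections of the boundary components, so that $m_f(W(P))\leq\sum_{i<k}\min(m_i,m_k)$. The estimate can also be made uniform in the section.

\begin{thm}\label{mainuniform}
Let $H$ be a subgroup of $A(U)$. Assume that $S$ is quasi-excellent, or that $S$ is local, or that $H$ is finitely generated. Then there are a finite set $\Sigma\subset S\setminus U$ of points of codimension at least two and a constant $c>0$ such that
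\[ c^{-1}\sum_{w\in\Sigma}m_f(w)\,\nu_w(P)\ \leq\ j(f;P)\ \leq\ c\sum_{w\in\Sigma}m_f(w)\,\nu_w(P) \]
for all $P\in H$ and all test traits $f$.
\end{thm}

\subsection{Rationality of the height jump}
Call $\Phi\colon\qq_{\geq0}^k\to\qq$ \emph{piecewise rational} if its domain is a finite union of sets, each cut out by strict or non-strict homogeneous linear inequalities over $\qq$, on each of which $\Phi$ is given by a rational function over $\qq$ that is homogeneous of weight one. The next result takes the place of \cite[Theorem 4.2(a)]{bhj}.

\begin{thm}\label{mainrational}
Let $P\in A(U)$ and $Q\in A^\vee(U)$. There are nowhere dense closed subschemes $Y_1,\ldots,Y_k$ of $S$ and a piecewise rational function $\Phi$ such that
\[ j(f;P,Q)=\Phi\bigl(m_f(Y_1),\ldots,m_f(Y_k)\bigr) \]
for all test traits $f$ that do not factor through any $Y_i$.
\end{thm}

\subsection{Vanishing of the height jump}
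For $s\in S$ let $K_s$ be the fraction field of the strict henselization of $O_{S,s}$. By flat base change, $\nu_s$ extends to a quadratic form on $A(K_s)$.

\begin{thm}\label{mainvanishing}
For $P\in A(K_s)$ the following are equivalent:
\begin{enumerate}[label=$(\alph*)$]
\item $\nu_s(P)=0$;
\item there is an $n>0$ such that $nP\in dA(K_s)$ for all integers $d$ invertible at $s$;
\item there are an $n>0$ and a prime $\ell$ such that $nP\in\bigcap_k\ell^kA(K_s)$.
\end{enumerate}
The quotient $\Lambda_s$ of $A(K_s)$ by the subgroup of such points is free of finite rank, and $\nu_s$ is positive definite on it.
\end{thm}

Let $\ell$ be invertible at $s$, and let $U_s$ be the preimage of $U$ in the strict henselization. Condition $(c)$ for $\ell$ says that the Kummer class of $P$ in $\qq_\ell\otimes\varprojlim_k H^1(U_s,A[\ell^k])$ is zero. This class is the $\ell$-adic analogue of the singularity of a normal function. Thus the locus where it is non-zero is closed and independent of $\ell$.

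If $s$ is the origin of $\mathbb{A}^{n+1}$ and $(A,P)$ is pulled back from an open subset of $\mathbb{P}^n$, then $\nu_s(P)$ is the canonical height of $P$ over the function field of $\mathbb{P}^n$. This is why we regard Theorem \ref{mainvanishing} as a local Lang--N\'eron theorem. Because no tameness is assumed, regularity can be dropped from its finiteness assertion.

\begin{cor}
Let $R$ be a complete noetherian local domain with separably closed residue field and fraction field $F$, and let $A_F$ be an abelian variety over $F$. Consider the points of $A_F(F)$ having a positive multiple that is divisible by all integers invertible in $R$. The quotient of $A_F(F)$ by this subgroup is free of finite rank.
\end{cor}
\begin{proof}
By the theorems of Cohen and Cohen--Gabber \cite[Expos\'e IV]{ilo}, $R$ is finite and generically \'etale over a complete regular local ring with the same residue field. Apply Theorem \ref{mainvanishing} to the Weil restriction of $A_F$.
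\end{proof}

The following example shows that $W(P)$ and the $Y_i$ cannot be read off from the boundary, as they can in \cite{bhj}.

\begin{example}\label{wild}
Let $k$ be algebraically closed of characteristic $p>2$. Let $E$ be the jacobian of the curve $Y^2=((X-1)^2-u)((X+1)^2-v)$ over $k[[u,v]][1/uv]$, and let $P$ be the difference of the two points at infinity. The computation in \cite[Example 8.6]{bhj} gives $\nu(P)=1/2$ at the closed point. Put $x=u^pv$ and $y=u+v^p$. Then
\[ k[[u,v]]=k[[x,y]][v]/(v^{p^2+1}-y^pv+x), \]
and the derivative of this polynomial is $-u^p$. So the extension is finite \'etale over $U=\{x\neq0\}\subset S=\Spec k[[x,y]]$.

Let $A/U$ be the Weil restriction of $E$, and regard $P$ as a section of $A$. Condition $(c)$ of Theorem \ref{mainvanishing} is the same for $A$ and for $E$, so $W(P)$ is the closed point of $S$. Hence $j(f;P)$ is comparable to $\min(v_f(x),v_f(y))$, although the boundary is the regular prime divisor $x=0$. Neither part of \cite[Theorem 4.2]{bhj} holds verbatim for $A$.
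\end{example}

\subsection{Variation of the canonical height}
Let $F$ be a number field or the function field of a curve. For a closed subscheme $Y$ of a projective variety over $F$, let $h_Y$ be the height relative to $Y$ \cite{silv}. It is a sum of local heights, and is bounded below away from $Y$. We put $h_\emptyset=0$.

\begin{thm}\label{mainheight}
Let $S$ be a smooth projective geometrically connected variety over $F$, let $P\in A(U)$, and put $W=W(P)$. Let $\hat h$ be the fiberwise canonical height for $\LL$. There is a constant $c>0$ such that for $u\in U(\bar F)$ we have
\[ c^{-1}h_W(u)-O(1)\ \leq\ h_{L(P)}(u)-\hat h(P_u)\ \leq\ c\,h_W(u)+O(1). \]
The function $u\mapsto\hat h(P_u)$ is the restriction of a Weil height for some $\qq$-line bundle on $S$ if and only if $W$ is empty.
\end{thm}

When $S$ is a curve, $W$ is empty, and we recover the theorem of Tate, Silverman and Green \cite{tate,green}, which is \cite[Theorem 4.3]{bhj}.

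\section{Connection with earlier work}\label{connection}

Over $\cc$, with a normal crossings boundary and unipotent monodromy, J.~I.~Burgos Gil, Holmes and de Jong \cite{bghj1} gave a formula for the jump in families of abelian varieties and proved its effectivity. Their estimate for the metric is our input at the archimedean places. Effectivity for variations of Hodge structure of weight $-1$ is proved in \cite{bghj2} and by P.~Brosnan and G.~Pearlstein \cite{bp}. The latter also show, in the unipotent normal crossings case, that the jump vanishes identically if and only if the singularity of the normal function does. This is the model for Theorem \ref{mainvanishing}. Our proof follows instead the boundedness argument of S.~Lang and A.~N\'eron \cite{ln}.

For quasi-projective schemes over a field or over $\zz$, effectivity is closely related to the nefness of the invariant adelic line bundle of X.~Yuan and S.~Zhang \cite[Chapter 6]{yz}. It is the easy part of Theorem \ref{mainbound}. Like theirs, our argument for it rests on Tate's limit, here in the local form used by G.~Call and Silverman \cite{cs}. For the upper bound we use the formula of \cite{bhj} in terms of resistive networks, and the least power principle used there.

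Holmes \cite{holmes} bounded the global jump for certain jacobians admitting a N\'eron model over a base of any dimension. If a multiple of $P$ extends to a smooth commutative group model of $A$ over $S$ with connected fibers, then Hensel's lemma gives condition $(b)$ of Theorem \ref{mainvanishing} everywhere, so $W(P)$ is empty. Over a curve, A.~Carney \cite{carney} has refined Green's theorem in a different direction, by removing the term $O(1)$.

\section{Base ideals}\label{ideals}

In this section we express the jump through the indeterminacy of the multiples $nP$.

\begin{lem}\label{tatelimit}
Let $R=O_{S,s}$, and let $0\neq z\in R$ be such that $\Spec R[1/z]$ maps into $U$. Assume that $s_0,\ldots,s_k$ generate $\LL$ on $A_{R[1/z]}$. There is an integer $C$ such that
\[ \bigl|\min_i\hat v(s_i(x))\bigr|\leq C\,v(z) \]
for every discrete valuation ring $(O,v)$ over $R$ in which $z\neq0$, and every point $x$ of $A$ over the fraction field of $O$.
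\end{lem}
\begin{proof}
Put $\delta(x)=\min_i\hat v(s_i(x))$. If finitely many sections $t_i$ generate a power of $\LL$, its ring of sections is finite over the graded $R[1/z]$-algebra generated by the $t_i$. Any other section $t$ therefore satisfies a homogeneous monic equation over that algebra. Clearing powers of $z$ gives $\hat v(t(x))\geq\min_i\hat v(t_i(x))-C'v(z)$, with $C'$ independent of $O$ and $x$. Applying this in both directions to the families $([n]^*s_i)$ and $(s_i^{\otimes n^2})$, we get
\begin{equation}\label{telescope}
|\delta(nx)-n^2\delta(x)|\leq C_n\,v(z).
\end{equation}

Now fix $O$. On the identity component of the N\'eron model, the $s_i$ generate the prolongation of $\LL$ up to bounded powers of a uniformizer. So $\delta$ is bounded on the $O$-points of that component. By \eqref{telescope}, with $n$ the order of the component group, $\delta$ is bounded on all points. The case $n=2$ then gives $4\sup|\delta|\leq\sup|\delta|+C_2v(z)$.
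\end{proof}

\begin{prop}\label{baseideals}
Let $R$ and $z$ be as above. After replacing $\lambda$ and $P$ by positive multiples, there are ideals $\fb_n\subset R$ and a constant $C$ such that
\[ n^2j(f;P)\ \leq\ v_f(\fb_n)\ \leq\ n^2j(f;P)+2C\,v_f(z) \]
for all $n\geq1$ and all traits $f\colon T\to\Spec R$ with $v_f(z)<\infty$.
\end{prop}
\begin{proof}
Replacing $\lambda$ by $3\lambda$, we may apply Lemma \ref{tatelimit}. As $R$ is factorial, after replacing $P$ by a multiple we can find $\sigma$ with $\divisor_S\sigma=0$ on $\Spec R$. Then $j(f;P)=-\hat v_f(f^*\sigma)$. Put
\[ b_{n,i}=z^C\,s_i(nP)/\sigma^{\otimes n^2}\in R[1/z]. \]
Lemma \ref{tatelimit} gives the stated inequalities for $\min_iv_f(b_{n,i})$. The jump is zero along the valuation of each height one prime of $R$, so the first inequality shows that $b_{n,i}\in R$. Let $\fb_n$ be the ideal generated by the $b_{n,i}$.
\end{proof}

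Every test trait with center $s$ has $v_f(z)<\infty$ for a suitable $z$. Hence
\begin{equation}\label{limit}
j(f;P)=\lim_{n\to\infty}v_f(\fb_n)/n^2\ \geq\ 0 .
\end{equation}
If $\lambda'$ is another polarization of $A_K$, then so are $a\lambda-\lambda'$ and $a\lambda'-\lambda$ for large $a$. By \eqref{limit}, for all discrete valuations $v$ of $K$ with center on $S$ we have
\begin{equation}\label{compare}
a^{-1}j(v;P,\lambda P)\leq j(v;P,\lambda'P)\leq a\,j(v;P,\lambda P).
\end{equation}
In particular $W(P)$ is independent of $\lambda$.

\begin{prop}\label{lower}
For each $w\in S\setminus U$ there is an integer $h>0$, depending only on $S$ and $w$, such that $h\,j(f;P)\geq m_f(w)\,\nu_w(P)$ for all $P$ and $f$.
\end{prop}
\begin{proof}
We may assume that the center $s$ of $f$ is a specialization of $w$. Using a finite affine cover, we may also assume that $S=\Spec B$, with $w$ given by a prime $\fp$. Let $v_1,\ldots,v_r$ be the normalized Rees valuations of $\fp$. Thus $b\in B$ is integral over $\fp^k$ if and only if $v_i(b)\geq kv_i(\fp)$ for all $i$ \cite[Chapter 10]{sh}. Put $h=\max_iv_i(\fp)$.

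The center $\fq_i$ of $v_i$ contains $\fp$. By the Zariski--Nagata theorem \cite[(38.3)]{nagata}, the order of an element of a regular ring does not drop under specialization. So $v_i(b)\geq\ord_{\fq_i}(b)\geq\ord_w(b)$, and $b^h$ is integral over $\fp^{\ord_w(b)}$. Hence $h\,v_f(b)\geq m_f(w)\ord_w(b)$ for all non-zero $b\in B$, and then for all non-zero $b\in O_{S,s}$. Apply this to the $\fb_n$ and use \eqref{limit}.
\end{proof}

We next approximate a trait by valuations of $K$, using the classical device of quadratic transforms.

\begin{prop}\label{approx}
Let $f$ be a test trait with center $s\notin U$, and put $R=O_{S,s}$. There are discrete valuations $v_n$ of $K$ with center $s$ such that:
\begin{enumerate}[label=$(\alph*)$]
\item $v_n\leq c_n\ord_s$ on $R$, for some constants $c_n$;
\item for $b\in R$, we have $v_n(b)=v_f(b)$ for large $n$ if $v_f(b)<\infty$, and $v_n(b)\to\infty$ otherwise;
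\item $j(v_n;P,Q)\to j(f;P,Q)$ for all $P$ and $Q$.
\end{enumerate}
\end{prop}
\begin{proof}
We define regular local rings $(R_n,\fm_n)$ with fraction field $K$ and local homomorphisms $R_n\to O_{T,t}$, starting from $R_0=R$. Choose $x_n\in\fm_n$ of least value $a_n$, taking $x_n=x_{n-1}$ if possible. Let $R_{n+1}$ be the localization of $R_n[\fm_n/x_n]$ at the center of the trait. The $a_n$ are finite since $s\notin U$, and they are non-increasing. So $a_n=a$ and $x_n=x$ for $n\geq n_0$, and $x\notin\fm_n^2$. Put $v_n=a\cdot\ord_{R_n}$.

If $b\in R_n$ has order $k$, then $b/x_n^k$ reduces modulo $x_n$ to a non-zero polynomial of degree at most $k$ over $R_n/\fm_n$. Such a polynomial has order at most $k$ at every prime. So $\ord_{R_{n+1}}\leq2\ord_{R_n}$ on $R_n$, which gives $(a)$.

For $n\geq n_0$, an element of $R_n$ is either a unit or divisible by $x$ in $R_{n+1}$. Each division lowers its value by $a$. So if $v_f(b)<\infty$, then $b$ is a unit times $x^{v_f(b)/a}$ in $R_n$ for large $n$. Otherwise $x^{n-n_0}$ divides $b$ in $R_n$. This gives $(b)$.

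It suffices to prove $(c)$ for $Q=\lambda P$. Choose $z$ with $v_f(z)<\infty$ and fix $k$. For large $n$, both $v_n$ and $v_f$ take the same values on $z$ and on $\fb_k$. Proposition \ref{baseideals} then gives $|j(v_n;P)-j(f;P)|\leq2Cv_f(z)/k^2$.
\end{proof}

\begin{cor}\label{dichotomy}
For a test trait $f$ with center $s$, we have $j(f;P)>0$ if and only if $s\in W(P)$.
\end{cor}
\begin{proof}
We may assume $s\notin U$. If $\nu_s(P)>0$, apply Proposition \ref{lower} with $w=s$. If $\nu_s(P)=0$, then $j(v_n;P)=0$ by \eqref{limit} and Proposition \ref{approx}$(a)$. So $j(f;P)=0$ by Proposition \ref{approx}$(c)$.
\end{proof}

It follows that the formation of $W(P)$ commutes with flat base change between regular schemes.

\section{Computing the jump, and the proof of Theorems \ref{mainbound} and \ref{mainrational}}\label{computing}

We now pass to a semistable curve over an alteration of $S$. We do not need this alteration to be regular.

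\subsection{Passing to a jacobian}
We may assume $A\neq0$. As $K$ is infinite, $A_K$ is a quotient of the jacobian $J$ of a smooth projective curve $C/K$ \cite[Theorem 10.1]{milne}. Dualizing gives a homomorphism $\varphi\colon A_K\to J$ with finite kernel. Let $\theta$ be the principal polarization of $J$ and put $\lambda'=\varphi^\vee\theta\varphi$. Fix $P$. For a discrete valuation $v$ of a finite extension of $K$, with center on $S$, write
\[ j'(v)=j(v;P,\lambda'P)=j(v;\varphi P,\theta\varphi P). \]
By \eqref{compare} and Corollary \ref{dichotomy} we have $j'(v)\geq0$, with strict inequality exactly when the center of $v$ lies in $W(P)$.

Over a finite extension $K'/K$, the point $\varphi P$ is the class of a divisor $D=\sum d_ix_i$, where $(C,x_1,\ldots,x_n)$ is a stable pointed curve of some genus $g$. Choose an alteration $M\to\overline{\mathcal{M}}_{g,n}$, with $M$ a regular integral scheme projective over $\zz$. We require that the universal curve $\mathcal{C}\to M$ be quasisplit, and smooth outside a strict normal crossings divisor $\bigcup Z_i$. Such an $M$ is obtained by applying, in turn, \cite[Th\'eor\`eme 16.6]{lmb}, \cite[Proposition 10.10]{bhj} and \cite[Theorem 8.2]{dj}. We also write $D$ for the divisor $\sum d_ix_i$ on $\mathcal{C}$.

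After enlarging $K'$, our pointed curve comes from a point of $M(K')$. Take the closure of its image in $S\times M$, and then a finite cover with function field $K'$. This gives a projective alteration $X\to S$ with function field $K'$, and a map $X\to M$.

\subsection{Resistive networks}
Let $\Gamma$ be a connected graph and $\dd$ a divisor of degree zero on it. A \emph{flow} is a rational $1$-chain $I$ on $\Gamma$ with boundary $\dd$. For rational resistances $\mu_e\geq0$ put
\[ \gr(\mu)=\min_I\sum_e\mu_eI(e)^2 . \]
The minimum is attained, since it is found by solving linear equations over $\qq$. By the least power principle \cite[Appendix A]{bhj}, $\gr(\mu)$ is the value at $(\dd,\dd)$ of the Green's function of the network obtained by contracting the edges with $\mu_e=0$. In particular $\gr$ is piecewise rational.

We use \cite[Propositions 2.5 and 8.2]{bhj} in the following form. Take a generically smooth quasisplit semistable curve over a trait with valuation $v$, and a divisor $D$ of relative degree zero in its smooth locus. Let $\dd$ be the multidegree of $D$, and let the $\mu_e$ be the thicknesses of the nodes. On the generic fiber the Deligne pairing satisfies $\pair{D,D}^{-1}=(D,\theta D)^*\pp$, and a generator $\tau$ of $\pair{D,D}^{-1}$ over the trait has
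\begin{equation}\label{network}
\hat v(\tau)=-\gr(\mu).
\end{equation}

\begin{prop}\label{localformula}
The scheme $X$ has a finite cover by affine opens $Y$ with the following property. There are a graph $\Gamma$ with a divisor $\dd$, non-zero functions $\alpha_e\in O(Y)$ indexed by its edges, and an element $\epsilon\in K'^\times\otimes\qq$, such that
\[ j'(v)=v(\epsilon)+\min_I\sum_ev(\alpha_e)I(e)^2 \]
for all discrete valuations $v$ of $K'$ with center on $Y$. Moreover, the dual graph of $\mathcal{C}$ at $v$ is obtained from $\Gamma$ by contracting the edges with $v(\alpha_e)=0$. Its thicknesses are the remaining $v(\alpha_e)$, and the multidegree of $D$ is the image of $\dd$.
\end{prop}
\begin{proof}
Let $x\in M$. Choose an affine neighborhood $V$ of $x$ on which each $Z_i$ has an equation $z_i$, and on which each non-empty intersection of the $Z_i$ is irreducible and contains $x$. Let $\Gamma$ be the dual graph at $x$ and $\dd$ the multidegree of $D$. The node $e$ has a local equation $uu'=\alpha_e$, with $\alpha_e$ a monomial in the $z_i$.

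Let $y\in V$, and let $\eta$ be the generic point of the intersection of those $Z_i$ which contain $y$. Then $\eta$ specializes to both $x$ and $y$. Under generization, a labelled dual graph changes by contracting the edges whose labels become units \cite[Proposition 7.4]{bhj}. No label at $y$ becomes a unit at $\eta$, and the exponents of a label at $y$ can be read off at $\eta$. So the labelled graph at $y$ is $(\Gamma,\alpha)$ with the unit edges contracted. This gives the last assertion for any $Y$ mapping into $V$.

Let $\sigma$ be a non-zero element of $(P,\lambda'P)^*\pp$ over $K$. Shrink $Y$ so that $\pair{D,D}^{-1}$ has a generator $\tau$ on $Y$, and so that $Y$ maps into an affine open of $S$ on which $\divisor_S\sigma$ has an equation $\epsilon_0\in K^\times\otimes\qq$. By \eqref{network} the formula holds with $\epsilon=\epsilon_0\cdot\tau/\sigma$.
\end{proof}

We call these opens $Y$ \emph{charts}. The key point is that effectivity on $S$ forces every term of the minimum to come from a regular function. Let $B$ be the integral closure of $O(Y)$. For a flow $I$ put $\epsilon_I=\epsilon\prod_e\alpha_e^{I(e)^2}$. Then $v(\epsilon_I)\geq j'(v)\geq0$ for all $v$ with center on $Y$. By Lemma \ref{krull}, some positive integer power of $\epsilon_I$ is represented by an element $b_I\in B$. Let $\fa\subset B$ be the ideal generated by all the $b_I$. Since the minimum is attained, we have
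\begin{equation}\label{keyideal}
j'(v)\leq v(\fa),\qquad\text{and}\qquad j'(v)=0\iff v(\fa)=0 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{mainbound}]
Put $W=W(P)$. By \eqref{keyideal} and Lemma \ref{krull}, the zero set of $\fa$ is the preimage of $W$ in $\Spec B$. So the preimage of $W$ in the normalization of $X$ is closed. The map from this normalization to $S$ is closed and surjective, so $W$ is closed. We have already seen that $W$ is independent of $\lambda$, and that it contains no point of $U$ and no point of codimension at most one.

The ideal $I_WB$ is finitely generated and lies in the radical of $\fa$. So $I_W^kB\subset\fa$ for some $k$, which we can take to be the same for all charts. Every discrete valuation $v$ of $K$ with center on $S$ extends to a discrete valuation of $K'$ with center on a chart. Hence $j'(v)\leq k\,m_v(W)$. With \eqref{compare} this proves the upper bound for valuations of $K$, and Proposition \ref{approx} extends it to all test traits.

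Let $w_1,\ldots,w_r$ be the generic points of $W$. Then $m_f(W)\leq\sum_im_f(w_i)$ and $\nu_{w_i}(P)>0$. So the lower bound follows from Proposition \ref{lower}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainrational}]
By Proposition \ref{approx} it suffices to prove the formula for discrete valuations $v$ of $K$. A multiple of $Q$ has the form $\lambda'P'$, so by bilinearity and symmetry it suffices to treat $j'(v)$.

Let $Y$ be a chart lying over an affine open $\Spec R$ of $S$, and write $\epsilon=(p/q)^{1/a}$ with $p,q\in O(Y)$. For $v$ with center on $\Spec R$, let $\Omega(v)$ be the finite set of vectors $(v'(p),v'(q),(v'(\alpha_e))_e)$, where $v'$ runs over the extensions of $v$ to $K'$ with center on $Y$. Extend $v$ to $\bar K$. The $v'$ are then the valuations induced by the $R$-homomorphisms from $O(Y)$ to the valuation ring of $\bar K$. So $\Omega(v)$ is defined in the valued field $\bar K$ by a first order formula with parameters in $R$, and this formula does not depend on $v$.

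Algebraically closed non-trivially valued fields admit quantifier elimination in the language with sorts for the field and the value group \cite[Theorem 2.1.1]{hhm}. Hence there are non-zero $g_1,\ldots,g_r\in R$ and a set $\Omega$, all independent of $v$, such that $\Omega(v)$ is the fiber of $\Omega$ over $(v(g_i))_i$. Here $\Omega$ is a Boolean combination of rational half-spaces through the origin, and we may take it inside the non-negative orthant.

Where the fiber of $\Omega$ is finite and non-empty, its lexicographically least element is a piecewise linear function of the base point. By Proposition \ref{localformula}, $j'(v)$ is therefore a piecewise rational function of the $v(g_i)$, as long as $v$ has center on $\Spec R$ and $\Omega(v)\neq\emptyset$. Every $v$ satisfies these two conditions for some chart.

As the $Y_i$ we take, for all charts, the complement of $\Spec R$ and closed subschemes of $S$ extending the $\Spec R/(g_i)$. The two conditions are then given by homogeneous linear inequalities in the $m_v(Y_i)$. Define $\Phi$ using the first chart for which they hold.
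\end{proof}

\section{Proof of Theorems \ref{mainvanishing} and \ref{mainuniform}}\label{vanishing}

\begin{proof}[Proof of Theorem \ref{mainvanishing}]
The case of the generic point is trivial. By flat base change we may assume that $S$ is strictly henselian local, with closed point $s$ and residue field $k$. Only finitely many points of codimension one lie outside $U$. So the values of $\nu_s$ on $A(K)$ have bounded denominators. Since $\nu_s(\ell^kP')=\ell^{2k}\nu_s(P')$, condition $(c)$ implies $(a)$. Clearly $(b)$ implies $(c)$.

Assume $(a)$. Then $W(P)$ is closed and misses $s$, so it is empty. In the notation of Section \ref{computing} we have $j'(v)=0$ for all $v$. After replacing $P$ by a multiple at the outset, we have a non-zero $\sigma\in(P,\lambda'P)^*\pp$ with $\divisor_S\sigma=0$. Then $\hat v(\sigma)=0$ for all $v$. Let $G=\Pic^0_{\mathcal{C}/M}$, which is a semiabelian scheme carrying a relatively ample line bundle \cite[9.4/1]{blr}. We prove $(b)$ in four steps.

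\emph{Step 1: a multiple of $\varphi P$ extends to $G$.}
On each chart we have $\fa=B$, so finitely many $b_I$ generate the unit ideal. Let $N$ be a common denominator of these flows $I$, for all charts. Let $v$ be a normalized discrete valuation of $K'$ with center on $X$. One of these flows has $v(\epsilon_I)=0=j'(v)$, so it attains the minimum in Proposition \ref{localformula}. Therefore $\sum v(\alpha_e)I(e)=0$ along every oriented cycle.

The dual graph of the minimal desingularization of $\mathcal{C}$ over $O_v$ is obtained by replacing each edge $e$ by a chain of $v(\alpha_e)$ edges. On this graph $NI$ is thus the gradient of an integer valued function. So $ND$ plus a vertical divisor has multidegree zero. Hence $N\varphi P$ lies in the identity component of the N\'eron model over $O_v$, which is the pullback of $G$ \cite[9.7/2]{blr}.

Let $X_1$ be the closure of the point $N\varphi P$ in $G\times_MX$. By the valuative criterion for discrete valuations of the function field \cite[Tag 0208]{stacks}, $X_1\to X$ is proper. So $X_1$ is projective over $S$, and $N\varphi P$ extends to a point $\xi\in G(X_1)$.

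\emph{Step 2: an ample bundle is trivial along all multiples of $\xi$.}
The biextension $(1\times\theta)^*\pp$ extends to $G\times_MG$ by \cite[Proposition 2.8]{bhj}. Let $\HH$ be its restriction to the diagonal, so that $[n]^*\HH\cong\HH^{\otimes n^2}$.

The bundle $\HH$ is relatively ample. Indeed, choose a symmetric, rigidified, relatively ample line bundle $\HH_0$ on $G$. The jacobian of the generic curve in characteristic zero has N\'eron--Severi group $\zz$. So positive powers of $\HH$ and $\HH_0$ agree on the generic fiber. They then agree on $G$, since both are rigidified and $G$ is smooth with connected fibers over the regular scheme $M$.

The rational section $\sigma^{\otimes N^2}$ of $\xi^*\HH$ has order $N^2\hat v(\sigma)=0$ at every discrete valuation $v$ of $K'$ with center on $X_1$. By Lemma \ref{krull} it is a generator on the normalization of $X_1$, and hence on some finite birational cover. Replace $X_1$ by this cover. Then $(n\xi)^*\HH$ is trivial for all $n$.

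\emph{Step 3: divisibility on the closed fiber.}
Let $X_0$ be the closed fiber of $X_1\to S$, a projective $k$-scheme. Put $G_0=G\times_MX_0$, and let $\xi_0$ be the restriction of $\xi$. For a sufficiently ample $O(1)$ on $X_0$, the bundle $\HH\otimes O(1)$ is ample on $G_0$. The sections of $G_0\to X_0$ are represented by a commutative group scheme $\Sec$ over $k$, which is open in the Hilbert scheme of $G_0$. The sections with a given Hilbert polynomial form an open subscheme of finite type \cite[\S4]{fga}.

By Step 2, all the $n\xi_0$ have the Hilbert polynomial of $(X_0,O(1))$. They therefore lie in finitely many connected components, and $n\xi_0\in\Sec^0(k)$ for some $n>0$.

Let $d$ be invertible in $k$. Multiplication by $d$ is \'etale on $G_0$, hence on $\Sec$ by the infinitesimal criterion. So it is surjective on the connected group $\Sec^0$, and also on $\Sec^0(k)$ because $k$ is separably closed. Thus $n\xi_0\in dG(X_0)$.

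\emph{Step 4: lifting.}
The scheme $[d]^{-1}(n\xi)$ is \'etale over $X_1$ and has a section over $X_0$. For a scheme proper over a henselian local ring, restriction to the closed fiber is bijective on global sections of \'etale sheaves of sets \cite[Expos\'e XII, \S5]{sga4}. So the section lifts, and $nN\varphi P\in dJ(K')$.

Choose $\psi\colon J\to A_K$ with $\psi\varphi=[a]$ and $a>0$. The norm of line bundles on $A^\vee$ gives a homomorphism $A(K')\to A(K)$ which is multiplication by $[K':K]$ on $A(K)$. Applying both maps gives $anN[K':K]P\in dA(K)$. This multiple of $P$ does not depend on $d$, so $(b)$ holds.

It remains to treat $\Lambda_s$. The form $\nu_s$ is positive semidefinite by \eqref{limit}. So its zeros form a subgroup, and it is positive definite on the quotient $\Lambda_s$, which is therefore torsion-free. This quotient embeds in the corresponding group for the completion of $S$, so we may assume that $S$ is complete, hence excellent.

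We use Gabber's finiteness theorem \cite[Expos\'e XIII, Th\'eor\`eme 1.1.1]{ilo}: under a morphism of finite type of quasi-excellent noetherian schemes, the higher direct images of a constructible sheaf of invertible torsion order are constructible. For $\ell$ invertible in $k$, it shows that $H^1(U,A[\ell])$ is finite. Hence so are $A(U)/\ell A(U)$ and $\Lambda_s/\ell\Lambda_s$.

Let $\Lambda'\subset\Lambda_s$ be a saturated subgroup of finite rank. It is finitely generated, since it carries a positive definite form with bounded denominators. Also $\Lambda'/\ell\Lambda'$ injects into $\Lambda_s/\ell\Lambda_s$, which bounds its rank. So $\Lambda_s$ itself has finite rank and is finitely generated.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainuniform}]
Let $\Lambda$ be the quotient of $H$ by the subgroup of those $P$ with $W(P)=\emptyset$. All the forms $j(f;\cdot)$ and $\nu_s$ descend to $\Lambda$.

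We first show that $\Lambda$ is finitely generated. This is clear if $H$ is. If $S$ is local with closed point $s$, then $\Lambda$ embeds in $\Lambda_s$. Suppose that $S$ is quasi-excellent. Let $\ell\in\{2,3\}$, and let $i$ be the inclusion of $U[1/\ell]$ in $S[1/\ell]$. By Gabber's theorem, $S[1/\ell]$ has a finite partition into connected locally closed strata on which $R^qi_*A[\ell]$ is locally constant and finite for $q\leq2$. Using the sequences
\[ 0\to A[\ell]\to A[\ell^k]\to A[\ell^{k-1}]\to0 \]
and induction, we see that $R^qi_*A[\ell^k]$ is locally constant on the same strata for $q\leq1$ and all $k$. The Kummer class of $nP$ is a section of $R^1i_*A[\ell^k]$. It vanishes at $s$ exactly when $nP\in\ell^kA(K_s)$, so this condition is constant along each stratum. By Theorem \ref{mainvanishing}, each stratum is contained in $W(P)$ or disjoint from it. As $S=S[1/2]\cup S[1/3]$, the group $\Lambda$ embeds in a finite product of groups $\Lambda_s$.

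Put $V=\Lambda\otimes\qq$, and let $N_s\subset V$ be the kernel of $\nu_s$. Let $s$ be a specialization of a point $w$. Since the sets $W(P)$ are closed, we have $N_s\subset N_w$. Equality holds if $s$ avoids the sets $W(P)$ for $P$ in a basis of $N_w$, and none of these contains $w$. By noetherian induction there is a finite set $\Sigma$ such that every $s$ is a specialization of some $w\in\Sigma$ with $N_s=N_w$. Discard the $w$ with $N_w=V$. The remaining points lie outside $U$ and have codimension at least two, and
\begin{equation}\label{strata}
W(P)=\bigcup_{w\in\Sigma,\ \nu_w(P)>0}\overline{\{w\}}\qquad\text{for all }P\in V .
\end{equation}
The lower bound now follows from Proposition \ref{lower}.

For the upper bound, we may fix one of the finitely many orderings $w_1,\ldots,w_r$ of $\Sigma$, and consider only those $f$ with $m_f(w_1)\geq\cdots\geq m_f(w_r)$. Put $V_k=N_{w_1}\cap\cdots\cap N_{w_k}$, so that $V_0=V$ and $V_r=0$. Choose a basis $\beta_1\sqcup\cdots\sqcup\beta_r$ of $V$ such that $\beta_k$ lifts a basis of $V_{k-1}/V_k$.

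Let $b\in\beta_k$. Theorem \ref{mainbound} and \eqref{strata} give $j(f;b)\leq c_1m_f(w_k)$. The coordinate function $x_b$ vanishes on $V_k$, and $\nu_{w_1}+\cdots+\nu_{w_k}$ is positive definite on $V/V_k$. So $x_b^2\leq c_2\sum_{i\leq k}\nu_{w_i}$, and
\[ x_b(P)^2\,j(f;b)\leq c_1c_2\sum_{i\leq k}m_f(w_i)\,\nu_{w_i}(P). \]
Finally $j(f;P)\leq\dim V\cdot\sum_bx_b(P)^2j(f;b)$, by the Cauchy--Schwarz inequality.
\end{proof}

\section{Proof of Theorem \ref{mainheight}}\label{variation}

For functions bounded from below, we write $\phi\asymp\phi'$ if each is at most a constant multiple of the other plus a constant. Replacing $P$ by a multiple, we may assume that $L=L(P)$ is a line bundle.

\subsection{The archimedean places}
Let $\|\cdot\|_\can$ be the canonical metric on $P^*\LL$, induced by the admissible metric on the Poincar\'e bundle. We use two known estimates.

The first is \cite[Theorem 1.1]{bghj1}. Suppose that a polarized abelian scheme over a smooth complex variety has unipotent monodromy around a normal crossings boundary, given near some point by $q_1\cdots q_k=0$. Let $\sigma$ be an algebraic generator of $P^*\LL$ on the complement of the boundary near that point. Then on a small neighborhood
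\begin{equation}\label{analytic}
\log\|\sigma\|_\can=\Psi(-\log|q_1|,\ldots,-\log|q_k|)+O(1),
\end{equation}
where $\Psi$ is continuous and homogeneous of weight one on $\rr_{\geq0}^k$.

The second concerns a smooth complex curve, with local coordinate $t$ and valuation $v$ at a boundary point. It says that
\begin{equation}\label{onevariable}
\log\|\sigma\|_\can=\hat v(\sigma)\log|t|+O(1).
\end{equation}
See \cite[Section 4]{green}. For jacobians of semistable curves this is also \cite[Proposition 10.6]{bhj}. The general case reduces to that one by a finite base change and \cite[Propositions 10.2, 10.3 and 10.8]{bhj}.

\begin{prop}\label{arch}
Let $S$ be smooth and projective over $\cc$, and give $L$ a smooth metric $\|\cdot\|_L$. Let $\rho_W$ be a local height function for $W=W(P)$. Then the function $j_\infty=\log(\|\cdot\|_\can/\|\cdot\|_L)$ on $U(\cc)$ is bounded below, and $j_\infty\asymp\rho_W$.
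\end{prop}
\begin{proof}
Trivialize the $3$-torsion and resolve singularities. This gives an alteration $\pi\colon S'\to S$, with $S'$ smooth and projective, such that the complement of $\pi^{-1}U$ has strict normal crossings and the monodromy is unipotent. We may also assume that $\pi^*W$ is a Cartier divisor.

Near a point of $S'$, write $\pi^*W=\sum a_i\divisor(q_i)$, and let $\sigma$ generate $\pi^*L$. By \eqref{analytic} we have $j_\infty\circ\pi=\Psi((-\log|q_i|)_i)+O(1)$. Given positive integers $m_i$, take an algebraic curve through the point whose orders of contact with the boundary components are the $m_i$. Let $f$ be the resulting test trait of $S$. By \eqref{onevariable} we have $\Psi(m)=-\hat v_f(\sigma)=j(f;P)$. Theorem \ref{mainbound} gives
\[ c^{-1}\sum a_im_i\leq\Psi(m)\leq c\sum a_im_i . \]
By homogeneity and continuity this holds on all of $\rr_{\geq0}^k$. Since $\rho_W\circ\pi=-\sum a_i\log|q_i|+O(1)$ and $S'(\cc)$ is compact, the result follows.
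\end{proof}

\subsection{The global estimate}

\begin{proof}[Proof of Theorem \ref{mainheight}]
Let $\mathcal{B}$ be the spectrum of the ring of integers of $F$, or the regular projective curve with function field $F$. Choose a projective model $\mathcal{S}$ of $S$ over $\mathcal{B}$. Spread out $A$, $\lambda$ and $P$ over an open subscheme with generic fiber $U$. By \cite[Theorems 4.1 and 8.2]{dj} there is an alteration $\pi\colon\mathcal{S}'\to\mathcal{S}$ with $\mathcal{S}'$ regular and projective over $\mathcal{B}$. Let $S'$ be its generic fiber. Let $L'$ and $\mathcal{W}'$ be the admissible extension and the set $W(\pi^*P)$ on $\mathcal{S}'$, and put $W'=\mathcal{W}'\cap S'$.

Put $E=\pi^*\divisor_S\sigma-\divisor_{S'}\sigma$ on $S'$. Its multiplicities are height jumps, so $E$ is effective. For a test trait $f$ of $S'$ we have
\[ j(\pi f;P)=\ord_tf^*E+j(f;\pi^*P). \]
By Corollary \ref{dichotomy}, it follows that $\pi^{-1}W=|E|\cup W'$.

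Let $u'\in S'(F')$ lie over $u\in U(\bar F)$, with $F'/F$ finite. At each finite place $v$ of $F'$ it defines a test trait $f_v$ of $\mathcal{S}'$. By \cite[Proposition 10.5]{bhj}, $\hat h(P_u)$ is the normalized degree of $P_u^*\LL$, computed with the canonical orders $\hat v$ and the canonical metrics. We also have $h_L(u)=h_{L'}(u')+h_E(u')+O(1)$. Comparing place by place gives
\begin{align*}
h_L(u)-\hat h(P_u)={}&h_E^{\fin}(u')+\frac1{[F':F]}\sum_{v\text{ finite}}j(f_v;\pi^*P)\log Nv\\
&+\frac1{[F':F]}\sum_{\tau\colon F'\to\cc}j_\infty(\tau u)+O(1).
\end{align*}
Here the superscript $\fin$ denotes the contribution of the finite places. In the function field case the last sum is absent, and $\log Nv$ means $\deg v$.

By Theorem \ref{mainbound} applied to $\mathcal{S}'$, the second term on the right is $\asymp h_{W'}^{\fin}(u')$. Closed subschemes with the same support have comparable local heights, up to bounded errors that vanish above almost all places of $F$ \cite{silv}. So the first two terms together are $\asymp h_W^{\fin}(u)$. By Proposition \ref{arch}, the third term is $\asymp$ the archimedean part of $h_W(u)$. This proves the inequalities. In particular $\hat h(P_u)=h_L(u)+O(1)$ if $W$ is empty.

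Suppose finally that $W$ is not empty, and that $\hat h(P_u)=h_{L_1}(u)+O(1)$ for a $\qq$-line bundle $L_1$. Then $h_{L\otimes L_1^{-1}}\asymp h_W$ on $U(\bar F)$. Since $W$ has codimension at least two, Bertini's theorem gives numerically equivalent integral complete intersection curves $C_0$ and $C_1$ in $S_{\bar F}$, both meeting $U$, such that $C_0$ misses $W$ and $C_1$ meets $W$. On $C_0$ the function $h_W$ is bounded, so $L\otimes L_1^{-1}$ has degree zero on $C_0$. On the normalization of $C_1$ the function $h_W$ is a height for a divisor of positive degree, so $L\otimes L_1^{-1}$ has positive degree on $C_1$. This is a contradiction.
\end{proof}

\end{document}
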